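\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\Ls}{L^\star}
\newcommand{\Lh}{\widehat L}
\newcommand{\F}{\mathrm F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}

\title{Tuning-free entrywise recovery for noisy matrix completion\\ without incoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard guarantees for recovering a whole low-rank matrix from uniformly sampled entries require incoherence, and one dominant row makes them vacuous. We give a polynomial-time method that needs no incoherence, no bound on the condition number and no lower bound on the signal strength. It is not told the rank, the noise level or the sampling rate. For every $n\times n$ matrix of rank $r$, given $nr$ samples up to logarithmic factors, its error at each entry is bounded by the noise level times a function of two reweighted leverage scores, one for the entry's row and one for its column. All scores are finite once the sampling rate exceeds the matrix's own identifiability threshold by logarithmic factors. At low noise, a debiased version competes entry by entry with an oracle that knows a singular subspace and samples at a somewhat lower rate. The logarithms are in $n$ and the numerical precision.
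\end{abstract}

\section{Introduction}

In noisy matrix completion one estimates a rank-$r$ matrix $\Ls\in\mathbb R^{n\times n}$ from the entries
\[
M_{ij}=\Ls_{ij}+E_{ij},\qquad (i,j)\in\Omega,
\]
where $E$ is noise and $\Omega$ contains each position with probability $p$. Yang and Ma \cite{YM} proved that the square-root nuclear norm estimator is statistically optimal without knowing the noise level. Their theorem, like the earlier one of Chen et al.\ \cite{CCFMY}, assumes that $\Ls$ is $\mu$-incoherent. It also requires $np\gtrsim\kappa^4\mu^2r^2\log^3n$, where $\kappa$ is the condition number, and that every nonzero singular value stands well above the noise.

That estimator adapts to one unknown scale. But every row and column has an unknown scale too, and the incoherence assumption restricts how much these can differ. For example, multiply the first row and the first column of the all-ones matrix by a huge number. The result is almost maximally coherent, so the theorems above say nothing about it. Yet it is determined by exactly the same sampling patterns as the all-ones matrix. Coherence does not distinguish it from $e_1e_1^\top$, which really cannot be completed. This leads to the following question.

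\medskip
\emph{For an arbitrary low-rank matrix, how accurately can each entry be estimated, and can an efficient tuning-free method reach that accuracy?}

\paragraph{Our contributions.}
We attach a score $\ell_i$ to each row and a score $\ell'_j$ to each column. These are leverage scores measured after the dominant rows or columns have been scaled down. Let $\sigma$ be the noise level. Up to logarithmic factors, we prove the following.
\begin{itemize}
\item A tuning-free estimator has error at most $\sigma\sqrt{n/p}\,\sqrt{(\ell_i+r/n)(\ell'_j+r/n)}$ at every entry of every rank-$r$ matrix. A companion estimator attains the usual spectral and Frobenius rates in the best rescaling of the matrix (Theorem~\ref{thm:main}).
\item Debiasing gives a smaller first-order error, with a remainder that is quadratic in the noise (Theorem~\ref{thm:debias}).
\item For each fixed matrix, the same scores give lower bounds on the Cram\'er--Rao variance and on the sampling rate needed for uniqueness (Theorem~\ref{thm:lower}).
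\end{itemize}

Two lines of earlier work are closest. Kelner et al.\ \cite{KLLST} recover $99\%$ of the rows and columns of an arbitrary low-rank matrix, but need regular or incoherent singular subspaces to recover the rest. Chen et al.\ \cite{CBSW} observed that suitable row and column weights can make a coherent matrix recoverable, and Wang et al.\ \cite{WZZ} proposed estimating such weights from uniform samples. The difficulty is that the right weights depend on huge entries that may never be observed. Our algorithm does not try to estimate them. It maintains weights that provably never fall below the ideal ones, and its error contracts in a norm with ideal weights on one side and computed weights on the other.

\paragraph{Notation.}
We write $\|X\|$, $\|X\|_\F$, $\|X\|_\infty$ and $\|X\|_{2,\infty}$ for the spectral norm, Frobenius norm, largest absolute entry and largest row norm. The map $\cP_\Omega$ zeroes the entries outside $\Omega$, and $X^+$ is the pseudoinverse. A \emph{line} is a row or a column. Constants hidden in $\lesssim$ and $O(\cdot)$ depend only on the constant $K$ below.

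\section{Main results}

We assume nothing about the fixed matrix $\Ls$ beyond its rank $r\ge1$.

\begin{assumption}\label{as:p}
The events $\{(i,j)\in\Omega\}$ are independent and have probability $p$.
\end{assumption}

\begin{assumption}\label{as:E}
The entries of $E$ are i.i.d., centered and independent of $\Omega$. They have variance $\sigma^2\ge0$ and sub-Gaussian norm at most $K\sigma$.
\end{assumption}

To define the scores, fix a cap $\beta>0$. Call $d\in[0,1]^n$ \emph{admissible} if all row leverage scores of $D\Ls$ are at most $\beta$, where $D=\diag(d)$. This means that $(D\Ls z)_i^2\le\beta\|D\Ls z\|^2$ for all $i$ and $z$. The next lemma is a version of the reweighting theorem of Cohen et al.\ \cite{CLMMPS}. Appendix~\ref{app:lower} contains a proof.

\begin{lemma}\label{lem:scores}
There is a coordinatewise greatest admissible vector $d$. For this $d$, define
\[
\ell_i=\sup_z\frac{(\Ls z)_i^2}{\|D\Ls z\|^2}\in[0,\infty],\qquad\text{with } 0/0=0.
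\]
Then $d_i^2=\min\{1,\beta/\ell_i\}$. At most $r/\beta$ weights are smaller than one, and at most $(r-\rank(D\Ls))/\beta$ are zero.
\end{lemma}

Define $d'$, $D'$ and $\ell'_j$ in the same way from $\Ls{}^\top$. Put $\bar\ell_i=\ell_i+r/n$ and $\bar\ell'_j=\ell'_j+r/n$. If no ordinary leverage score exceeds $\beta$, then $D=D'=I$ and the scores are the ordinary ones. In general a score can be much larger than one. A bound that involves an infinite score is understood to be void.

Our estimators receive the observed entries and a relative numerical precision $\varepsilon\in(0,1]$. Set
\[
\Lambda=\log(n/\varepsilon),\qquad
\tau=\Lambda^5\big(\sigma+\varepsilon\|\Ls\|_\infty\big)\sqrt{n/p}.
\]
Running times count real arithmetic operations and singular value decompositions.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $K$, and a randomized algorithm running in time $\mathrm{poly}(n,\Lambda)$ with the following property. Suppose that Assumptions~\ref{as:p} and~\ref{as:E} hold and that $np\ge Cr\Lambda^5$. Define the weights and scores with the cap $\beta=cp/\Lambda^5$. With probability $1-O(n^{-3})$, the algorithm returns matrices $L^{\rm ent}$ and $L^{\rm lr}$ such that
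\begin{equation}\label{eq:entry}
|L^{\rm ent}_{ij}-\Ls_{ij}|\lesssim\tau\sqrt{\bar\ell_i\,\bar\ell'_j}\qquad\text{for all }i,j,
\end{equation}
and
\begin{equation}\label{eq:norms}
\rank(L^{\rm lr})\lesssim r,\qquad
\|D(L^{\rm lr}-\Ls)D'\|\lesssim\tau,\qquad
\|D(L^{\rm lr}-\Ls)D'\|_\F\lesssim\tau\sqrt r.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:debias}
In the setting of Theorem~\ref{thm:main}, suppose that the $r$-th singular value $\sigma_D$ of $D\Ls D'$ is positive. From the same input, one can compute in time $\mathrm{poly}(n,\Lambda)$ a matrix $L^{\rm deb}$ such that, with probability $1-O(n^{-3})$, for all $i,j$,
\[
|L^{\rm deb}_{ij}-\Ls_{ij}|\lesssim
\sigma\log n\,\sqrt{\frac{\bar\ell_i}{p}+\frac{\bar\ell'_j}{p}+\frac{\bar\ell_i\bar\ell'_j}{p^2}}
+\frac{\tau^2}{\sigma_D}\sqrt{\bar\ell_i\,\bar\ell'_j}.
\]
\end{theorem}

For the lower bounds, consider an oracle that knows the column space of $\Ls$ and fits column $j$ by least squares. Given $\Omega$, it estimates $\Ls_{ij}$ with variance $\sigma^2\mathsf V_{ij}$, where
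\[
\mathsf V_{ij}=\sup_z\frac{(\Ls z)_i^2}{\sum_{k:(k,j)\in\Omega}(\Ls z)_k^2}.
\]
Under Gaussian noise this is the Cram\'er--Rao bound in the submodel $\{\Ls+\Ls ze_j^\top\}$, whose members all have rank at most $r$. Call row $i$ \emph{tight} if $\mathbb P\{\mathsf V_{ij}\ge\ell_i/(16p)\}\ge3/4$ for each $j$.

\begin{theorem}\label{thm:lower}
Under Assumption~\ref{as:p}, the following hold for every $\Ls$ and every cap $\beta>0$, and likewise with rows and columns exchanged.
\begin{enumerate}
\item[(a)] If $p\le\beta/(8r)$, then every row is tight.
\item[(b)] Suppose that all $\ell_i$ are finite, so that $\sum_id_i^2\ell_i=r$. The rows that are not tight contribute at most $16rp/\beta$ to this sum.
\item[(c)] Suppose that $p\le\beta/4$ and some $\ell_i$ is infinite. With probability at least $1-4^{-n}$, another matrix of rank at most $r$ agrees with $\Ls$ on $\Omega$.
\end{enumerate}
\end{theorem}

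\paragraph{Incoherent matrices.}
If $\Ls$ is $\mu$-incoherent and $np$ exceeds a large multiple of $\mu r\Lambda^5$, then $D=D'=I$. Theorem~\ref{thm:main} then gives spectral, Frobenius and entrywise errors of order $\tau$, $\tau\sqrt r$ and $\tau\mu r/n$. Unlike in \cite{YM,CCFMY}, the sample size is linear in $\mu r$ and the singular values play no role. For bounded $\kappa,\mu,r$ and a strong signal, the bounds of those papers are sharper by logarithmic factors.

\paragraph{Arbitrary row and column scales.}
Let $\Ls=\diag(u)L^0\diag(v)$, where $L^0$ is $\mu$-incoherent and the scales $|u_i|,|v_j|\ge1$ are arbitrary and unknown. Under the same sample size condition, the weights $1/|u_i|$ are admissible, so $\ell_i\le u_i^2\mu r/n$. The error at $(i,j)$ is therefore $O(|u_iv_j|\tau\mu r/n)$, even if $\Ls$ is almost maximally coherent.

\paragraph{Sample complexity for each matrix.}
Suppose that, at sampling rate $p_0$, the matrix $\Ls$ is the only completion of rank at most $r$ with probability at least $1/2$. By Theorem~\ref{thm:lower}(c), all scores at cap $4p_0$ are finite, which also forces $r\le4p_0n$. Hence \eqref{eq:entry} covers every entry once $p$ exceeds a large multiple of $\Lambda^5p_0$.

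\paragraph{Comparison with the oracle.}
Take $\varepsilon\|\Ls\|_\infty\le\sigma$. Consider an entry with $\min\{\ell_i,\ell'_j\}\le p$ and $\max\{\ell_i,\ell'_j\}\ge r/n$. The first condition excludes only a block with at most $r/\beta$ rows and $r/\beta$ columns. If
\[
\sigma_D\ge\Lambda^{10}\sigma n\sqrt{\min\{\bar\ell_i,\bar\ell'_j\}/p},
\]
then Theorem~\ref{thm:debias} bounds the error by $O(\sigma\log n\sqrt{\max\{\ell_i,\ell'_j\}/p})$. By Theorem~\ref{thm:lower}(a), this is at most a constant times the typical Cram\'er--Rao standard deviation at the sampling rate $cp/(8r\Lambda^5)$. Part (b) removes the factor $r$ from this comparison for lines that carry most of the weighted leverage.

\section{Outline of the proof}

We first learn weights and a pilot estimate that is accurate in spectral norm. We then use the pilot to express each row as a combination of other rows, which yields the entrywise bounds.

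Fix $\gamma\in(0,10^{-4})$, small enough in terms of $K$, and set $\beta=10^{-4}\gamma^3p/\Lambda^5$. The constant $C$ is chosen after $\gamma$. We may thus assume that $n$ is large, $\Lambda^5\le n$ and $r\le\gamma^2\beta n$. We write w.h.p.\ for probability $1-O(n^{-10})$, conditionally on the preceding steps. There are $O(n^3)$ such events in all.

We use the matrix Bernstein inequality \cite{Tropp} in the following form. Let $X_k$ be independent centered matrices with dimensions at most $n^2$ and $\|X_k\|\le B$. Suppose that $\sum_k\mathbb EX_kX_k^\top$ and $\sum_k\mathbb EX_k^\top X_k$ have norm at most $v$. Then w.h.p.
\begin{equation}\label{eq:bern}
\Big\|\sum_kX_k\Big\|\le C_0\big(\sqrt{v\log n}+B\log n\big),
\end{equation}
where $C_0$ is absolute.

Call a set $\mathcal I$ of rows \emph{balanced} if $|\mathcal I|\ge n/4$ and
\begin{equation}\label{eq:bal}
\|D\Ls z\|^2\le6\|D_{\mathcal I}\Ls_{\mathcal I,\cdot}z\|^2\qquad\text{for all }z.
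\end{equation}
Define balanced sets of columns in the same way. Assign every row, and every column, independently and uniformly to one of three groups. Apply \eqref{eq:bern}, with $v=B=\beta$, to the outer products of the rows of an orthonormal basis for the column space of $D\Ls$. Together with the transposed argument, this shows that w.h.p.\ all six groups are balanced. We condition on the groups from now on.

\paragraph{Step 1: Learning the weights.}
The pilot uses only the data in one block $\mathcal I\times\mathcal J$. Let $\hat p$ be the observed fraction of that block, and set
\[
q=\frac{\hat p}{100\Lambda^2},\qquad \eta=\frac\gamma\Lambda,\qquad \alpha=\frac{\gamma\eta^2q}{\Lambda},\qquad
\|X\|_\alpha=\max\Big\{\|X\|,\frac{\|X\|_{2,\infty}}{\sqrt\alpha}\Big\}.
\]
Note that $\|XY\|_\alpha\le\|X\|_\alpha\|Y\|$.

We split the observations into \emph{batches} as follows. Condition on the number $m$ of observed positions in the block. Draw $\lceil20\Lambda^2\rceil$ independent Bernoulli$(q)$ subsets of the block. W.h.p.\ their union has at most $m/2$ elements. Map the union into the observed positions by a uniformly random injection. Since the observed positions form a uniform $m$-set, this is a uniformly random injection into the block. We may therefore treat the images as independent Bernoulli$(q)$ sets that are independent of $E$. Overlapping batches share noise, and the analysis allows for this.

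The algorithm maintains an estimate $\Lh$ and positive weights $W=\diag(w)$ and $W'=\diag(w')$. It has two subroutines.

\medskip\noindent
\textsc{Trim}$(s)$. Put $b=s\alpha/\eta$ and take a new batch $\Omega_1$. Lower each $w_i$ to the largest $x\le w_i$ such that
\begin{equation}\label{eq:trim}
\frac1q\sum_{j:(i,j)\in\Omega_1}\min\big\{b^2,\ x^2(w'_j)^2(M-\Lh)_{ij}^2\big\}\le4s^2\alpha .
\end{equation}
Then do the same for the columns with another batch. Let $\bar M_{ij}$ be the point closest to $M_{ij}$ among those within distance $b/(w_iw'_j)$ of $\Lh_{ij}$. The matrix $\bar M$ stays fixed until the next call. A \emph{sketch} is a matrix $Z=\Lh+q^{-1}\cP_{\Omega_2}(\bar M-\Lh)$ formed from a new batch $\Omega_2$.

\medskip\noindent
\textsc{Flatten}$(Y,\lambda)$. Let $P=WYY^\top W(WYY^\top W+\lambda^2I)^{-1}$. While some $P_{ii}>\alpha$, halve $w_i$ and recompute $P$. Return $P$. The routine \textsc{Flatten}$'$ does the same with $W'$. The output satisfies $\|P\|_\alpha\le\|P^{1/2}\|_\alpha\le1$.

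\medskip\hrule\smallskip
\noindent\textbf{Algorithm 1.} The pilot estimator on a block
\smallskip\hrule\smallskip
\noindent\textbf{Initialization.} Set $W=W'=I$, $\Lh=0$ and $s_0=n^3\|\cP_{\Omega_0}M\|_\F$, where $\Omega_0$ is a batch.

\noindent\textbf{Levels.} For $t=0,1,\dots,\lceil\log_2(n^5/\varepsilon)\rceil$, put $s=2^{-t}s_0$ and $\lambda=42\eta s$, and do the following.
\begin{enumerate}
\item If more than $\gamma qn^2$ positions of a new batch have $|(M-\Lh)_{ij}|>\gamma^{-1}s\sqrt{\alpha/n}$, leave the loop. Otherwise store $(W,W',\Lh,s)$.
\item Call \textsc{Trim}$(s)$.
\item Set $Q=\alpha I$. Repeat $\lceil\Lambda\rceil$ times, with a new sketch $Z$ in each call:
\[
P\leftarrow\textsc{Flatten}(ZW'Q^{1/2},\lambda),\qquad Q\leftarrow\textsc{Flatten}'(Z^\top WP^{1/2},\lambda).
\]
\item For a new sketch $Z$, put $\widetilde Z=WZW'$. Redefine $\Lh$ by $W\Lh W'=\widetilde Z-(I-P)\widetilde Z(I-Q)$.
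\end{enumerate}
\textbf{Output.} Restore the state stored $h=\lceil\log_2(\Lambda/\gamma^3)\rceil$ levels before the last stored one. Call \textsc{Trim}$(s)$, \textsc{Flatten}$(\Lh W',6s)$ and \textsc{Flatten}$'(\Lh^\top W,6s)$, in that order. Let $A=U\Sigma V^\top$ be the part of the singular value decomposition of $W\Lh W'$ with singular values at least $6s$. Return $(W,W',A,s)$.
\smallskip\hrule\medskip

The algorithm uses fewer than $20\Lambda^2$ batches. If $s_0=0$ or a step is undefined, it returns $(I,I,0,0)$.

\begin{lemma}\label{lem:pilot}
Algorithm 1 runs in time $\mathrm{poly}(n,\Lambda)$. Suppose that $\mathcal I$ and $\mathcal J$ are balanced, and put
\[
H=W\Ls_{\mathcal I,\mathcal J}W'-A,\qquad \Delta=D_{\mathcal I}W^{-1},\qquad \Delta'=D'_{\mathcal J}(W')^{-1}.
\]
With probability $1-O(n^{-5})$:
\begin{enumerate}
\item[(i)] $48\beta\le\alpha\le200\beta$ and $\sigma\sqrt{n\log n/p}\le s\lesssim\tau$;
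\item[(ii)] $\Delta,\Delta'\preceq I$, $\rank(A)\lesssim r$, and $\|U\|_{2,\infty},\|V\|_{2,\infty}\le\sqrt{2\alpha}$;
\item[(iii)] $\|H\Delta'\|_\alpha+\|H^\top\Delta\|_\alpha\lesssim s$.
\end{enumerate}
\end{lemma}

\paragraph{Step 2: Expressing a row through other rows.}
Fix $i\notin\mathcal I$ and $j\notin\mathcal J$. Let $O$ be the diagonal $0/1$ matrix that marks the observed positions in $\mathcal I\times\{j\}$, and let
\[
\cR_U=U(U^\top OU)^+U^\top O
\]
be the corresponding least squares fit. Define $\cR_V$ in the same way from $V$ and the observed positions in $\{i\}\times\mathcal J$. Set
\begin{equation}\label{eq:a}
\hat a=(A^\top)^+\cR_VW'M_{i,\mathcal J}^\top,\qquad a=\cR_U^\top\hat a .
\end{equation}
The vector $a$ is supported on the observed positions of column $j$, and it is independent of the noise there.

\begin{lemma}\label{lem:row}
Condition on a pilot satisfying (i)--(iii), and suppose that $\ell_i<\infty$. Let $X=\Ls_{\cdot,\mathcal J}D'_{\mathcal J}$ and $F=(I-UU^\top)WX_{\mathcal I,\cdot}$. Then $\|F\|_{2,\infty}\lesssim\tau\sqrt\beta$, and w.h.p.
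\[
\|U^\top a\|+\sqrt p\,\|a\|\lesssim\sqrt{\bar\ell_i},\qquad
\|a^\top F\|+\|X_{i,\cdot}-a^\top WX_{\mathcal I,\cdot}\|\lesssim\tau\sqrt{\bar\ell_i}.
\]
\end{lemma}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Run Algorithm 1 on the whole matrix and set $L^{\rm lr}=W^{-1}A(W')^{-1}$. Then $D(\Ls-L^{\rm lr})D'=\Delta H\Delta'$. By Lemma~\ref{lem:pilot}, this matrix has norm $O(\tau)$ and rank $O(r)$, which proves \eqref{eq:norms}.

Next run Algorithm 1 on each of the nine blocks formed by the groups. For an entry $(i,j)$, choose groups $\mathcal I\not\ni i$ and $\mathcal J\not\ni j$ by a fixed rule, and set
\[
L^{\rm ent}_{ij}=a^\top WM_{\mathcal I,j}.
\]
Suppose that both scores are finite. The definition of $\ell'_j$ and the balance of $\mathcal J$ give $(y^\top\Ls e_j)^2\le6\ell'_j\|y^\top X\|^2$ for all $y$. By duality, $\Ls e_j=Xz$ for some $z$ with $\|z\|^2\le6\ell'_j$. Hence
\[
L^{\rm ent}_{ij}-\Ls_{ij}=(a^\top WX_{\mathcal I,\cdot}-X_{i,\cdot})z+a^\top WE_{\mathcal I,j}.
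\]
By Lemma~\ref{lem:row}, the first term is $O(\tau(\bar\ell_i\ell'_j)^{1/2})$. Since $W\preceq I$, the second is w.h.p.\ $O(\sigma(\bar\ell_i\log n/p)^{1/2})$, which is $O(\tau(\bar\ell_i/n)^{1/2})$. This proves \eqref{eq:entry}. \qed

\subsection{Proof of Lemma~\ref{lem:pilot}}

Here and in Appendix~\ref{app:level}, the symbols $L,M,E,D,D'$ denote restrictions to the block. Every argument about rows also applies to columns.

W.h.p.\ $p/2\le\hat p\le2p$, which gives the bounds on $\alpha$ and shows that $q\ge\alpha\ge1/n$. Also w.h.p.\ $\|E\|\le\nu:=C_1\sigma\sqrt n$, where $C_1\ge1$ depends only on $K$ \cite[Theorem 4.4.5]{Ver}. Put $s^\star=\nu/(\eta\sqrt\alpha)$. Let $P_0$ be the orthogonal projector onto the column space of $DL$. Admissibility and \eqref{eq:bal} give
\begin{equation}\label{eq:P0}
(P_0)_{ii}\le6\beta\le\alpha/8 .
\end{equation}

Call a state \emph{good at level $s$} if
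\begin{equation}\label{eq:good}
w\ge d,\qquad w'\ge d',\qquad \|D(L-\Lh)W'\|_\alpha\le s,\qquad \|D'(L-\Lh)^\top W\|_\alpha\le s .
\end{equation}
Lowering weights preserves the last two conditions. These conditions allow an entry of $W(L-\Lh)W'$ to be enormous when both of its computed weights are far above the ideal ones.

The next three lemmas are proved in Appendix~\ref{app:level}. They hold for each fixed $E$ with $\|E\|\le\nu$, with probabilities taken over the batches.

\begin{lemma}\label{lem:flat}
Suppose that $w\ge d$ and $Y=LG+\Theta$ for some $G$, where $\|D\Theta\|_\alpha\le\lambda/6$. Then $w\ge d$ still holds after \textsc{Flatten}$(Y,\lambda)$.
\end{lemma}

\begin{lemma}\label{lem:trim}
Suppose that the state is good at level $s\ge s^\star$. W.h.p.\ it is still good after \textsc{Trim}$(s)$, every line of $W(\bar M-\Lh)W'$ has norm at most $4s\sqrt\alpha$, and every line of $M-\bar M$ has at most $16\eta^2/\alpha$ nonzero entries.
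\end{lemma}

\begin{lemma}\label{lem:level}
Suppose that the state is good at level $s\ge s^\star$. W.h.p.\ steps 2--4 produce a state that is good at level $s/2$.
\end{lemma}

\paragraph{The first level.}
The Paley--Zygmund inequality, applied to $(E_{ij}-x)^2$, gives a constant $c_K>0$ such that
\begin{equation}\label{eq:anti}
\mathbb P\{|E_{ij}-x|\ge\sigma/2\}\ge c_K\qquad\text{for all }x\in\mathbb R.
\end{equation}
Thus $m_0=\|\cP_{\Omega_0}M\|_\F$ is w.h.p.\ at least $\sigma/2$. Also $m_0\lesssim n(\|L\|_\infty+\sigma)$. By \eqref{eq:P0} we have $\|DL\|_\infty^2\le\alpha\|DL\|_\F^2$, so a Chernoff bound gives, w.h.p.,
\[
\|DL\|_\F\le\sqrt{2/q}\,\|\cP_{\Omega_0}(DL)\|_\F\le\sqrt{2/q}\,(m_0+\sqrt n\,\nu)\lesssim n^{3/2}m_0 .
\]
Hence $\|DL\|_\alpha\lesssim n^2m_0$, and the initial state is good at level $s_0$. If $m_0=0$, then $\sigma=0$, $DL=0$ and $LD'=0$, so the default output satisfies the lemma. We now assume that $m_0>0$.

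\paragraph{The stopping level.}
Let $N$ count the positions in the whole block at which $|(M-\Lh)_{ij}|$ exceeds the threshold in step 1. Condition on $E$ and the earlier batches. By a Chernoff bound, w.h.p.\ the state is stored if $N\le\gamma n^2/2$, and the loop ends if $N\ge2\gamma n^2$.

Suppose that the state is good at level $s\ge s^\star$. The rows of $D(M-\Lh)W'$ then have norm at most $2s\sqrt\alpha$. By Lemma~\ref{lem:scores}, all but $2r/\beta$ lines have ideal weight one, and hence computed weight one. Therefore
\[
N\le4\gamma^2n^2+2nr/\beta\le6\gamma^2n^2,
\]
and the state is stored. By Lemma~\ref{lem:level} and induction, the state is good and is stored at every level $s\ge s^\star$ of the loop.

For the other direction, condition on all batches and on the noise in their union. This determines every iterate $\Lh$. At least half of the block, and so at least $n^2/32$ positions, lies outside the union. By \eqref{eq:anti}, w.h.p.\ each iterate has at least $c_Kn^2/64\ge2\gamma n^2$ residuals of size at least $\sigma/2$. No state is therefore stored once the threshold falls below $\sigma/2$.

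Consequently the last stored level $\bar s$ satisfies
\[
\frac\gamma2\,\sigma\sqrt{n/\alpha}\le\bar s\le\max\{2s^\star,\ \varepsilon n^{-5}s_0\}.
\]
We have $2^h\lesssim\Lambda$, $s^\star\lesssim\sigma n\Lambda$ and $s_0\ge n^3\sigma/2$, so the restored level $s=2^h\bar s$ exists. Recall that $s^\star=C_1\gamma^{-1}\Lambda\sigma\sqrt{n/\alpha}$. For $\gamma\le1/(2C_1)$ we obtain $s^\star\le s\lesssim\tau$. This proves (i) and shows that the restored state is good.

\paragraph{The output.}
The last three calls preserve \eqref{eq:good}. This follows from Lemma~\ref{lem:trim}, and from Lemma~\ref{lem:flat} with $\Theta=(\Lh-L)W'$ and its column version.

Let $A_0=W\Lh W'$. The diagonal entries of $A_0A_0^\top(A_0A_0^\top+36s^2I)^{-1}$ are at most $\alpha$, since lowering column weights only decreases $A_0A_0^\top$. The same bound holds for $A_0^\top$. Splitting the singular values at $6s$ gives the bounds on $U$ and $V$. It also shows that $\|A_0-A\|\le6s$ and that every line of $A_0-A$ has norm at most $6s\sqrt{2\alpha}$.

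Let $\hat r=\rank(A)$. The matrix $\Delta U=D\Lh W'V\Sigma^{-1}$ has norm at most one. It lies within spectral distance $1/6$ of $DLW'V\Sigma^{-1}$, which has rank at most $r$. Moreover $\Delta_{ii}=1$ whenever $d_i=1$. Hence
\[
\hat r-2\alpha r/\beta\le\|\Delta U\|_\F^2\le r+\hat r/36 ,
\]
which proves (ii).

For (iii), we have $\|\Delta H\|\le s+6s$. It remains to bound each column $y=\Delta He_j$. Since $(I-P_0)\Delta H=-(I-P_0)\Delta A$,
\[
\|(I-P_0)y\|=\|(I-P_0)\Delta HVV^\top e_j\|\le7s\sqrt{2\alpha}.
\]
Write $H=W(M-\Lh)W'-WEW'+(A_0-A)$. By Lemma~\ref{lem:trim}, the vector $y$ has norm $O(s\sqrt\alpha)$ outside a set of at most $16\eta^2/\alpha$ coordinates. So does $P_0y$. By \eqref{eq:P0}, those coordinates carry at most a fraction $2\eta^2$ of $\|P_0y\|^2$. Therefore $\|P_0y\|\lesssim s\sqrt\alpha$, and $\|y\|\lesssim s\sqrt\alpha$. This bounds $\|H^\top\Delta\|_\alpha$, and the transposed argument bounds $\|H\Delta'\|_\alpha$.

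\paragraph{Running time.}
The left side of \eqref{eq:trim} is piecewise linear in $x^2$, so \textsc{Trim} reduces to sorting. In one level, $\|W\Lh W'\|$ grows to at most $2(\|W\Lh W'\|+nb/q)$. All weighted inputs to \textsc{Flatten} thus have norm at most $e^{O(\Lambda)}s$. Since $P_{ii}\le w_i^2\|Y_{i,\cdot}\|^2/\lambda^2$, each call halves each weight $O(\Lambda)$ times. \qed

\subsection{Proof of Lemma~\ref{lem:row}}

We begin with a fact about least squares. For each fixed matrix $G$ with at most $n$ columns, w.h.p.
\begin{equation}\label{eq:ls}
U^\top OU\succeq\tfrac p2I,\qquad \|\cR_UG\|\le2\|G\|_\alpha .
\end{equation}
The first bound follows from \eqref{eq:bern} with $B=2\alpha$ and $v=2\alpha p$. For the second, let $G^\perp=(I-UU^\top)G$, so that $\|G^\perp\|_\alpha\le3\|G\|_\alpha$. Apply \eqref{eq:bern} to
\[
U^\top OG^\perp=\sum_k(O_{kk}-p)U_{k,\cdot}^\top G^\perp_{k,\cdot},
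\]
with $B=5\alpha\|G\|_\alpha$ and $v=18\alpha p\|G\|_\alpha^2$. Its norm is at most $p\|G\|_\alpha/2$. Since $\cR_UG=UU^\top G+\cR_UG^\perp$, this proves \eqref{eq:ls}. The same holds for $\cR_V$.

Now $WX_{\mathcal I,\cdot}=(A+H)\Delta'$, so $F=(I-UU^\top)H\Delta'$ and $\|F\|_\alpha\lesssim s$. This gives the bound on $\|F\|_{2,\infty}$.

By \eqref{eq:bal} and duality, $\Ls_{i,\cdot}=a_0^\top D_{\mathcal I}\Ls_{\mathcal I,\cdot}$ for some $a_0$ with $\|a_0\|^2\le6\ell_i$. Thus $W'M_{i,\mathcal J}^\top=(A+H)^\top\Delta a_0+W'E_{i,\mathcal J}^\top$, and
\[
A^\top\hat a=A^\top\Delta a_0+\zeta,\qquad \zeta=\cR_VH^\top\Delta a_0+\cR_VW'E_{i,\mathcal J}^\top .
\]
The first part of $\zeta$ has norm $O(s\sqrt{\ell_i})$, by \eqref{eq:ls} and (iii). In the basis $V$, the second part has $O(r)$ coordinates. Each is a linear form in independent noise whose coefficient vector has norm at most $\sqrt{2/p}$. So w.h.p.\ the second part has norm $O(\sigma\sqrt{r\log n/p})$, which is $O(s\sqrt{r/n})$ by (i). Hence $\|\zeta\|\lesssim s\bar\ell_i^{1/2}$.

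The nonzero singular values of $A$ are at least $6s$, so $\|\hat a\|\lesssim\bar\ell_i^{1/2}$. (If $s=0$, then $\hat a=0$.) It follows that
\begin{equation}\label{eq:ahat}
X_{i,\cdot}-\hat a^\top WX_{\mathcal I,\cdot}=(a_0^\top\Delta H-\zeta^\top)\Delta'-\hat a^\top H\Delta'
\end{equation}
has norm $O(s\bar\ell_i^{1/2})$.

Finally, \eqref{eq:ls} gives $U^\top a=U^\top\hat a$, $\|a\|\le\sqrt{2/p}\,\|\hat a\|$ and $\|a^\top F\|=\|\hat a^\top\cR_UF\|\lesssim s\|\hat a\|$. The vector $\hat a$ lies in the range of $U$, and $a-\hat a$ is orthogonal to that range. Therefore $(a-\hat a)^\top WX_{\mathcal I,\cdot}=a^\top F$. Combining this with \eqref{eq:ahat} finishes the proof. \qed

\section{Prior art}

\paragraph{Matrix completion under incoherence.}
The theory of exact recovery began with Cand\`es and Recht \cite{CR}. The optimal sample size of order $\mu rn\log n$ was recently obtained in \cite{Hariri,Yan}. This exceeds $n^2$ when a single line has leverage of constant order. In the noisy case, \cite{NW,Klopp} replace incoherence by a bound on the entries. Their errors scale with $\max\{\sigma,\|\Ls\|_\infty\}$ and do not vanish with the noise. Noise-proportional entrywise bounds under incoherence appear in \cite{CCFMY,YM}, and efficient debiased estimators in \cite{CFMY}.

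\paragraph{Coherent matrices.}
One can avoid incoherence by sampling according to leverage scores \cite{CBSW,EWW}, which requires control of the sampling. For uniform sampling, the idea of flattening leverage by weights is due to \cite{CBSW,WZZ}. Kelner et al.\ \cite{KLLST} iterate on fresh samples and discard lines with large residuals. Their algorithm is much faster than ours. For whole matrices with regular or incoherent subspaces, their error is $r^{1.5+o(1)}\|E\|_\F$. Our \textsc{Trim} is a weighted form of their filtering step.

\paragraph{Borrowed techniques.}
The ideal weights and the monotonicity behind Lemma~\ref{lem:flat} come from \cite{CLMMPS}, and are related to Forster's transform \cite{Forster}. Following ridge leverage scores along a decreasing ridge parameter appears in \cite{KLMMS}. Step 3 of Algorithm 1 is a reweighted noisy power method \cite{HP}, and stagewise completion with fresh samples was used in \cite{HW}. The separation of sparse and spread-out vectors is standard in robust PCA \cite{CSPW}. Expressing a row through other rows follows \cite{ADSS}. Our debiasing has the doubly robust form of \cite{Dwivedi} and uses Gross's golfing scheme \cite{Gross}. The new element is the invariant \eqref{eq:good}, which lets these tools work although the ideal weights remain unknown.

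\section{Discussions}

Under uniform sampling, the global incoherence assumption can be replaced by a bound for each entry that is valid for every low-rank matrix. Three gaps remain.
\begin{itemize}
\item \emph{Logarithms.} The constants are large, and the sample size depends on $\log(1/\varepsilon)$. We do not know whether the bounds hold with a cap of order $p/\log n$.
\item \emph{Exact optimality at each entry.} The lower bound does not match the term $\bar\ell_i\bar\ell'_j/p^2$ or the floor $r/n$, and Theorem~\ref{thm:lower}(a) loses a factor $r$ in the sampling rate. The best possible entrywise error for a given weak signal is also left open.
\item \emph{Other noise models.} Lemmas~\ref{lem:flat}--\ref{lem:level} use only $\|E\|\le\nu$. The stopping rule and the entrywise step use independence of the noise, and would need changes to handle dependence or outliers.
\end{itemize}

\appendix

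\section{Proofs of Lemmas~\ref{lem:flat}--\ref{lem:level}}\label{app:level}

\subsection{Proof of Lemma~\ref{lem:flat}}

It suffices to show that $P_{ii}\le\alpha$ whenever $w\ge d$ and $w_i<2d_i$. Minimizing a quadratic gives
\[
P_{ii}=\min_u\big\{\|u\|^2+\lambda^{-2}\|(e_i-u)^\top WY\|^2\big\}.
\]
Put $\rho=w_i/d_i<2$ and take $u^\top=\rho e_i^\top P_0DW^{-1}$. By \eqref{eq:P0}, $\|u\|^2\le\rho^2\alpha/8$. Since $(I-P_0)DL=0$,
\[
\|(e_i-u)^\top WY\|=\rho\|e_i^\top(I-P_0)D\Theta\|\le2\rho\sqrt\alpha\,\|D\Theta\|_\alpha\le\rho\lambda\sqrt\alpha/3 .
\]
Hence $P_{ii}\le4\alpha(1/8+1/9)<\alpha$. \qed

\subsection{Proof of Lemma~\ref{lem:trim}}

Since $\nu\le\eta s\sqrt\alpha$, condition \eqref{eq:good} gives
\begin{equation}\label{eq:res}
\|D(M-\Lh)W'\|_{2,\infty}\le1.1\,s\sqrt\alpha .
\end{equation}
Fix a row $i$. Let $\hat f(x)$ be the left side of \eqref{eq:trim}, and let $f(x)$ be its mean. Both functions are continuous and nondecreasing, and both vanish at zero. Each summand of $\hat f$ is at most $b^2/q=\gamma s^2\alpha/\Lambda$.

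By \eqref{eq:res}, $f(d_i)\le2s^2\alpha$. A Chernoff bound gives $\hat f(d_i)\le4s^2\alpha$ w.h.p., so the new weight is at least $d_i$. If $f(w_i)>16s^2\alpha$, choose $x_0<w_i$ with $f(x_0)=16s^2\alpha$. W.h.p.\ $\hat f(x_0)>4s^2\alpha$, so the new weight is below $x_0$. In every case $f\le16s^2\alpha$ at the new weight.

The same argument applies to the columns, and trimming them only decreases the row sums. This proves the bound on the line norms. At each nonzero entry of $M-\bar M$, the corresponding entry of $W(\bar M-\Lh)W'$ has magnitude $b$. A line thus contains at most $16s^2\alpha/b^2=16\eta^2/\alpha$ such entries. \qed

\subsection{Proof of Lemma~\ref{lem:level}}

Assume the conclusions of Lemma~\ref{lem:trim}.

\paragraph{Step 1: the weights stay above the ideal weights.}
Consider any point in step 3 or 4 of the algorithm at which $w\ge d$ and $w'\ge d'$. Let $Z$ be a new sketch. Let $R$ be a matrix that is determined before $Z$ is drawn and satisfies $\|R\|_\alpha\le1$. We bound the three terms of
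\[
Z-L=(Z-\bar M)-(M-\bar M)+E .
\]

The matrix $W(Z-\bar M)W'$ has independent centered entries of size at most $b/q$. Their variances sum to at most $16s^2\alpha/q$ along each line. Apply \eqref{eq:bern} to this matrix with $B=b/q$ and $v=16s^2\alpha/q$. Apply it also to each row of $W(Z-\bar M)W'R$, with $B=b\sqrt\alpha/q$ and $v=16s^2\alpha^2/q$. W.h.p.
\begin{equation}\label{eq:sk}
\max\big\{\|W(Z-\bar M)W'\|,\ \|W(Z-\bar M)W'R\|_\alpha\big\}\le C_0(4\sqrt\gamma+\gamma)\eta s\le\eta s .
\end{equation}

Next let $S=D(M-\bar M)W'$ and $k=16\eta^2/\alpha$. Entrywise $|M-\bar M|\le|M-\Lh|$, so \eqref{eq:res} bounds the rows of $S$. Each column of $S$ has at most $k$ nonzero entries, and hence
\[
\|Sz\|^2\le\sum_i\|S_{i,\cdot}\|^2\sum_{j:S_{ij}\ne0}z_j^2\le k\|S\|_{2,\infty}^2\|z\|^2 .
\]
Each row has at most $k$ nonzero entries too, so $\|S_{i,\cdot}R\|\le\sqrt{k\alpha}\,\|S_{i,\cdot}\|$. Thus $\|S\|$ and $\|SR\|_\alpha$ are both at most $5\eta s$.

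The noise contributes at most $\nu/\sqrt\alpha\le\eta s$ in either norm. Adding the three terms gives
\begin{equation}\label{eq:tot}
\max\big\{\|D(Z-L)W'\|,\ \|D(Z-L)W'R\|_\alpha\big\}\le7\eta s=\lambda/6 .
\end{equation}
Take $R=Q^{1/2}$. By Lemma~\ref{lem:flat}, the next call to \textsc{Flatten} preserves $w\ge d$. The transposed argument, with $R=P^{1/2}$, applies to \textsc{Flatten}$'$. By induction, $w\ge d$ and $w'\ge d'$ hold throughout the level.

\paragraph{Step 2: the power iteration captures the clipped matrix.}
Write $\bar B=W\bar MW'$, always with the current weights. Let $\widetilde Y_k$ be the input to the $k$-th call in step 3, multiplied by the weights that this call produces. Put $g_1=\alpha^{-1/2}$ and $g_{k+1}=1+g_k/2$. We claim that after call $k$ there is a matrix $G_k$ such that
\begin{equation}\label{eq:pow}
\|\bar B-\widetilde Y_kG_k\|\le3k\lambda,\qquad \|G_k\|\le g_k,
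\end{equation}
with $\bar B^\top$ in place of $\bar B$ when $k$ is even.

For $k=1$, take $G_1=\alpha^{-1/2}I$ and use \eqref{eq:sk}. Suppose that the claim holds for an odd $k$; the even case is symmetric. Let $\Pi$ project onto the left singular vectors of $\widetilde Y_k$ with singular values at least $2\lambda/g_k$. Then
\[
\|(I-\Pi)\bar B\|\le(3k+2)\lambda ,
\]
and this remains true when the column weights are lowered. On the range of $\Pi$, the eigenvalues of $P$ are at least $(1+g_k^2/4)^{-1}$. So $\Pi=P^{1/2}G_{k+1}$ for some $G_{k+1}$ with $\|G_{k+1}\|\le g_{k+1}$. After the next call,
\[
\bar B^\top-\widetilde Y_{k+1}G_{k+1}=\bar B^\top(I-\Pi)-W'(Z-\bar M)^\top W\Pi .
\]
By \eqref{eq:sk}, this has norm at most $3(k+1)\lambda$, which proves the claim.

We have $g_k\le2+2^{1-k}\sqrt n$, so $g_k\le3$ in the last two calls. A row call always gives $\|(I-P)\widetilde Y_k\|\le\lambda/2$, and a column call gives the same bound with $Q$. Thus \eqref{eq:pow} shows that $\|(I-P)\bar B\|$ and $\|\bar B(I-Q)\|$ are at most $7\Lambda\lambda$ at the end of step 3. By \eqref{eq:sk}, the sketch in step 4 satisfies
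\begin{equation}\label{eq:cap}
\max\big\{\|(I-P)\widetilde Z\|,\ \|\widetilde Z(I-Q)\|\big\}\le8\Lambda\lambda .
\end{equation}

\paragraph{Step 3: the error contracts.}
The new estimate satisfies $W\Lh W'=\widetilde ZQ+P\widetilde Z(I-Q)$. Therefore
\[
D(L-\Lh)W'=DLW'(I-Q)-D(Z-L)W'Q-DW^{-1}P\widetilde Z(I-Q).
\]
By \eqref{eq:tot} and \eqref{eq:cap}, the first term has spectral norm at most $8\Lambda\lambda+\lambda/6$. It is unchanged by left multiplication by $P_0$, and $\|P_0\|_\alpha\le1$, so the same bound holds in $\|\cdot\|_\alpha$. In that norm the second term is at most $\lambda/6$, by \eqref{eq:tot} with $R=Q$. The third is at most $8\Lambda\lambda$, because $DW^{-1}\preceq I$ is diagonal and $\|P\|_\alpha\le1$. Hence
\[
\|D(L-\Lh)W'\|_\alpha\le17\Lambda\lambda=714\gamma s\le s/2 .
\]
The update is symmetric in rows and columns, so the last condition in \eqref{eq:good} follows in the same way. \qed

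\section{Proof of Theorem~\ref{thm:debias}}

Fix an entry $(i,j)$ with finite scores. Let $\mathcal I_1,\mathcal I_2$ be the row groups that do not contain $i$, and let $\mathcal J_1,\mathcal J_2$ be the column groups that do not contain $j$.

From the pilot on $\mathcal I_1\times\mathcal J_1$, take $W$, $U$ and the vector $a$ of \eqref{eq:a}. From the pilot on $\mathcal I_2\times\mathcal J_2$, take $W'$, $V$ and the vector $a'$ given by the transposed construction. Thus $a'$ is supported on the observed positions in $\{i\}\times\mathcal J_2$. Put
\[
X=\Ls_{\cdot,\mathcal J_1}D'_{\mathcal J_1},\quad Y=D_{\mathcal I_2}\Ls_{\mathcal I_2,\cdot},\quad
F=(I-UU^\top)WX_{\mathcal I_1,\cdot},\quad F'=(I-VV^\top)W'Y_{\cdot,\mathcal J_2}^\top .
\]
Lemma~\ref{lem:row} applies to $(a,X,F)$, and its transposed form applies to $(a',Y^\top,F')$. None of these objects depends on the data in $\mathcal I_1\times\mathcal J_2$, and we condition on them.

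\paragraph{The estimator.}
Let $T$ be the space of matrices $UG_1^\top+G_2V^\top$ on the block $\mathcal I_1\times\mathcal J_2$, and let $\cP_T$ be the orthogonal projector onto it. We have $\|\cP_T(e_ke_l^\top)\|_\F^2\lesssim\beta$ for all $k,l$. Put $t_1=\lceil\log_2n\rceil$. As before, form $t_1$ batches $\Omega_t$ in this block, now with rate $q_1=\hat p/(5t_1)\asymp p/\log n$. Define
\[
\Phi_0=\cP_T(aa'^\top),\qquad \Phi_t=\Phi_{t-1}-q_1^{-1}\cP_T\cP_{\Omega_t}\Phi_{t-1},\qquad
\Gamma=\sum_{t=1}^{t_1}q_1^{-1}\cP_{\Omega_t}\Phi_{t-1}+\Gamma_0 .
\]
Here $\Gamma_0$ is the matrix of least Frobenius norm that is supported on $\Omega$ and satisfies $\cP_T\Gamma_0=\Phi_{t_1}$. If there is none, set $\Gamma_0=0$. The estimator is
\[
L^{\rm deb}_{ij}=a^\top WM_{\mathcal I_1,j}+M_{i,\mathcal J_2}W'a'-\langle\Gamma,WM_{\mathcal I_1,\mathcal J_2}W'\rangle .
\]
It involves only observed entries.

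By \eqref{eq:bern}, w.h.p.\ each $q_1^{-1}\cP_T\cP_{\Omega_t}\cP_T$ is within $1/2$ of $\cP_T$ in operator norm, and so is $p^{-1}\cP_T\cP_\Omega\cP_T$. Then $\Gamma_0$ exists, $\|\Phi_t\|_\F\le2^{-t}\|\Phi_0\|_\F$, and telescoping gives $\cP_T\Gamma=\cP_T(aa'^\top)$. Moreover,
\[
\|\Gamma_0\|_\F\le\frac1n\sqrt{\frac2p}\,\|\Phi_0\|_\F,\qquad
\|\Gamma\|_\F\lesssim\sqrt{\frac{\log n}p}\,\|\Phi_0\|_\F .
\]
Lemma~\ref{lem:row} gives
\[
\|\Phi_0\|_\F\le\|U^\top a\|\,\|a'\|+\|a\|\,\|V^\top a'\|\lesssim\sqrt{\bar\ell_i\bar\ell'_j/p}.
\]

\paragraph{The noise.}
The estimator is a linear form in the data on three disjoint sets of positions. Its coefficients are independent of the noise at those positions. W.h.p.\ the noise therefore contributes
\[
O\big(\sigma\sqrt{\log n}\,(\|a\|+\|a'\|+\|\Gamma\|_\F)\big),
\]
which is bounded by the first term in the theorem.

\paragraph{The bias.}
Apply \eqref{eq:bal} on both sides. The matrix $D_{\mathcal I_2}\Ls_{\mathcal I_2,\mathcal J_1}D'_{\mathcal J_1}$ has rank $r$, and its $r$-th singular value is at least $\sigma_D/6$. Let $\Psi$ be its pseudoinverse. Since $\Ls$ also has rank $r$, we have $\Ls=X\Psi Y$, with $\|\Psi\|\le6/\sigma_D$.

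The component of $W\Ls_{\mathcal I_1,\mathcal J_2}W'$ orthogonal to $T$ is $R=F\Psi F'^\top$. The matrix $aa'^\top-\Gamma$ is orthogonal to $T$. So the remaining error equals
\[
-\big(X_{i,\cdot}-a^\top WX_{\mathcal I_1,\cdot}\big)\Psi\big(Y_{\cdot,j}-Y_{\cdot,\mathcal J_2}W'a'\big)+a^\top Ra'-\langle\Gamma,R\rangle .
\]
By Lemma~\ref{lem:row}, the first two terms are $O(\tau^2(\bar\ell_i\bar\ell'_j)^{1/2}/\sigma_D)$. The same lemma gives $\|R\|_\infty\lesssim\beta\tau^2/\sigma_D$.

Each $\Phi_{t-1}$ lies in $T$, so $\langle\Phi_{t-1},R\rangle=0$ and $\|\Phi_{t-1}\|_\infty\lesssim\sqrt\beta\,\|\Phi_{t-1}\|_\F$. The scalar case of \eqref{eq:bern} gives, w.h.p.,
\[
\big|\langle q_1^{-1}\cP_{\Omega_t}\Phi_{t-1},R\rangle\big|
\lesssim\Big(\sqrt{\frac{\log n}{q_1}}+\frac{\sqrt\beta\log n}{q_1}\Big)\|\Phi_{t-1}\|_\F\|R\|_\infty
\lesssim\frac{\log n}{\sqrt p}\,\|\Phi_{t-1}\|_\F\|R\|_\infty .
\]
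Also $|\langle\Gamma_0,R\rangle|\le n\|\Gamma_0\|_\F\|R\|_\infty$. Summing over $t$ yields
\[
|\langle\Gamma,R\rangle|\lesssim\frac{\beta\log n}{p}\cdot\frac{\tau^2}{\sigma_D}\sqrt{\bar\ell_i\bar\ell'_j}.
\]
Since $\beta\log n\le p$, a union bound over the entries completes the proof. \qed

\section{Proofs of Lemma~\ref{lem:scores} and Theorem~\ref{thm:lower}}\label{app:lower}

Let $x_1,\dots,x_n\in\mathbb R^r$ be the rows of a basis matrix for the column space of $\Ls$. Put $G_d=\sum_kd_k^2x_kx_k^\top$.

\subsection{Proof of Lemma~\ref{lem:scores}}

For $t\ge0$, consider the set of $d\in[0,1]^n$ such that $d_i^2x_ix_i^\top\preceq\beta(G_d+tI)$ for all $i$. It is nonempty, compact and closed under coordinatewise maxima, so it has a greatest element $d(t)$. For $t=0$ it is the set of admissible vectors. As $t\downarrow0$, the vector $d(t)$ decreases to an admissible vector that dominates $d(0)$. The limit is therefore $d=d(0)$.

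Increasing one weight cannot violate the constraint of any other row. If $\ell_i<\infty$, admissibility and maximality thus give $d_i^2=\min\{1,\beta/\ell_i\}$. If $\ell_i=\infty$, then $d_i=0$, since otherwise $\ell_i\le d_i^{-2}$.

For $t>0$, the numbers $d_i(t)^2x_i^\top(G_{d(t)}+tI)^{-1}x_i$ sum to at most $r$. By maximality, each of them equals $\beta$ when $d_i(t)<1$. For small $t$ this covers every $i$ with $d_i<1$, so there are at most $r/\beta$ such indices.

Finally, let $\mathcal Z=\{i:d_i=0\}$ and $N_t=\sum_{i\in\mathcal Z}d_i(t)^2x_ix_i^\top$. For small $t$,
\[
\beta|\mathcal Z|=\tr\big(N_t(G_{d(t)}+tI)^{-1}\big).
\]
The $r$ eigenvalues of the matrix on the right lie in $[0,1]$. Since $N_t\to0$ and $G_{d(t)}\succeq G_d$, the min--max principle shows that at least $\rank(G_d)=\rank(D\Ls)$ of them tend to zero. This proves the last claim. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

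\emph{(a)} Choose $z$ attaining the supremum that defines $\ell_i$. If $\ell_i=\infty$, this means that $D\Ls z=0$ and $(\Ls z)_i\ne0$. With probability at least $1-rp/\beta\ge7/8$, column $j$ has no observation in a row with $d_k<1$. By Markov's inequality, with probability at least $7/8$ the other rows contribute at most $8p\|D\Ls z\|^2$ to the denominator in $\mathsf V_{ij}$. When both events occur, $\mathsf V_{ij}\ge\ell_i/(8p)$.

\smallskip
\emph{(b)} All weights are positive, so we can choose the basis with $G_d=I$. Then $\ell_i=\|x_i\|^2$. Let $\Pi$ project onto the span of $\{x_k:d_k<1,\ (k,j)\in\Omega\}$. Its law does not depend on $j$, and
\[
\sum_id_i^2\,\mathbb E\|\Pi x_i\|^2=\mathbb E\tr\Pi\le rp/\beta .
\]
It thus suffices to show that every row with $\mathbb E\|\Pi x_i\|^2\le\ell_i/16$ is tight.

For such a row, $y=(I-\Pi)x_i$ satisfies $\|y\|^2\ge\ell_i/2$ with probability at least $7/8$. Only rows with $d_k=1$ contribute to $\sum_{k:(k,j)\in\Omega}(x_k^\top y)^2$, and their sampling is independent of $y$. The conditional mean of this sum is at most $p\|y\|^2$, so the sum is at most $8p\|y\|^2$ with probability at least $7/8$. Since $x_i^\top y=\|y\|^2$, the two events together give $\mathsf V_{ij}\ge\|y\|^2/(8p)\ge\ell_i/(16p)$.

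\smallskip
\emph{(c)} The set $\mathcal Z$ of zero weights is nonempty. The vectors in the column space of $\Ls$ that are supported on $\mathcal Z$ form a space of dimension $r-\rank(D\Ls)\ge\beta|\mathcal Z|$. By Markov's inequality, each column has fewer than $\beta|\mathcal Z|$ observations in $\mathcal Z$ with probability at least $3/4$. The columns are independent, so with probability at least $1-4^{-n}$ some column $j$ has this property. A nonzero vector $u$ in that space then vanishes at every observed position of column $j$. The matrix $\Ls+ue_j^\top$ has rank at most $r$ and agrees with $\Ls$ on $\Omega$. \qed

\end{document}
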